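\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{gap}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{quest}[prob]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\check H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title{Homotopy dimension and the relation gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a presentation of a virtually free group which requires three relators although its relation module is generated by two elements. This solves the relation gap problem. The same group is the fundamental group of a finite complex which is dominated by a finite $2$-complex but is not homotopy equivalent to any two-dimensional Hausdorff space. Both lower bounds come from factoring maps through acyclic Peano continua.
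\end{abstract}

\maketitle

\section{Introduction}

The usual lower bounds for the number of relators of a group, and for the dimension of a homotopy type, are homological. For relators, the bound comes from abelianizing the group of relations.

\begin{defn}
Let $G=F/R$ be a finitely presented group, where $F$ is free of finite rank. Conjugation makes $R/[R,R]$ a $\Z G$-module, the \emph{relation module}. The \emph{relation gap} of $F/R$ is the least number of normal generators of $R$ in $F$ minus the least number of generators of the relation module.
\end{defn}

\begin{prob}[The relation gap problem]\label{problem}
Can the relation gap of a finitely presented group be positive?
\end{prob}

The problem dates from the 1970s; see \cite{Gruenberg} and the survey \cite{Harlander}. Bestvina and Brady constructed groups which have finitely generated relation modules but no finite presentation \cite{BB}. Finitely presented candidates were proposed by Bridson and Tweedale \cite{BT} and by Gruenberg and Linnell \cite{GL}. In those examples the relation module has few generators, and what is missing is a lower bound on the number of relators. In the other direction, Linton proved that a right-orderable group with a cyclic relation module is a one-relator group \cite{Linton}. We know of no earlier solution of Problem \ref{problem}.

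For dimension, Wall showed that the homological bound is sharp except possibly when it equals two \cite{Wall} (dimension one also needs the Stallings--Swan theorem). A connected complex $K$ satisfies his condition $D(2)$ if $H_i(\widetilde K)=0$ for $i>2$ and $H^3(K;M)=0$ for every $\Z\pi_1(K)$-module $M$. Every complex dominated by a $2$-complex satisfies $D(2)$. A recent preprint of OpenAI constructs a finite $D(2)$ complex which is not homotopy equivalent to a \emph{finite} $2$-complex \cite{OpenAI}. That statement leaves room for a two-dimensional model which is infinite or locally complicated.

The \emph{homotopy dimension} takes all such models into account. It is the least covering dimension of a Hausdorff space in a given homotopy type. Conner and Kent showed that the fundamental group of a planar Peano continuum decides whether its homotopy dimension is one or two \cite{CK}. We prove a similar result one dimension up for the group
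\begin{equation}\label{pres}
G=\langle\, x,y,t \mid xyx=yxy,\ \ aba=bab,\ \ x^3=1\,\rangle,
\end{equation}
where $a$ and $b$ abbreviate the words $a=t(xy)^3t^{-1}$ and $b=x^{-1}a$.

\begin{thm}\label{main}
Let $G$ be the group \eqref{pres}.
\begin{enumerate}
\item The group $G$ is virtually free. It is the fundamental group of a finite $3$-complex $K$ with the integral homology of a circle such that $K\vee\mathbb S^2$ is homotopy equivalent to a finite $2$-complex.
\item Every finite connected complex $Y$ with $\pi_1(Y)\cong G$ and $H_2(Y;\Z)=0$ has homotopy dimension at least three.
\end{enumerate}
\end{thm}

\begin{cor}\label{dtwo}
There is a finite $D(2)$ complex with virtually free fundamental group and homotopy dimension three. In particular, it is not homotopy equivalent to any $2$-complex, finite or infinite, or to any two-dimensional metric space.
\end{cor}

Applying Theorem \ref{main} to presentation complexes answers Problem \ref{problem}.

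\begin{thm}\label{gap}
The relation module of \eqref{pres} is generated by the first two relators, but every finite presentation of $G$ has at least as many relators as generators. Thus \eqref{pres} has relation gap one.
\end{thm}

Several ingredients are due to others. Our obstruction, Theorem \ref{obstruction}, says that torsion must lie in a finitely generated perfect subgroup. For $2$-complexes this follows from Howie's towers of infinite cyclic covers \cite{Howie81,Howie82} and an observation of Adams \cite{Adams}, and that case suffices for Theorem \ref{gap}. The passage from relation modules to $D(2)$ complexes goes back to Dyer (see \cite{Harlander}), and we use it in the form of Quillen's plus construction, as Mannan does \cite{Mannan}. We have been able to consult only the abstract of \cite{OpenAI}, and we use nothing from it. We believe that it also combines towers with a plus construction, and we claim no priority for that strategy. What we contribute is the group \eqref{pres} and the extension of the obstruction to all two-dimensional spaces.

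\section{Relation modules and $D(2)$ complexes}

A relator which is redundant in the relation module can be cancelled by a $3$-cell. The following form of this fact is well known \cite{Harlander,Mannan}, and we include the short proof.

\begin{prop}\label{plus}
Let $L$ be the $2$-complex of a finite presentation of a group $\pi$ with relators $r_1,\dots,r_m,s$, and let $N\subset L$ be obtained by omitting the $2$-cell of $s$. Suppose that $r_1,\dots,r_m$ generate the relation module. Then one can attach a $3$-cell to $L$ so that the resulting complex $K$ satisfies
\[
H_*(K;\Z)\cong H_*(N;\Z)\qquad\text{and}\qquad K\vee \mathbb S^2\simeq L.
\]
\end{prop}

\begin{proof}
Let $\widetilde N$ be the preimage of $N$ in the universal cover $\widetilde L$. The first homology of the $1$-skeleton of $\widetilde L$ is the relation module, so the hypothesis says that $H_1(\widetilde N)=0$. Let $e$ be a lift of the $2$-cell of $s$. Choose $\delta\in C_2(\widetilde N)$ with $\partial\delta=\partial e$, and put $\sigma=e-\delta$. Then $C_2(\widetilde L)=C_2(\widetilde N)\oplus\Z\pi\cdot\sigma$, where the second summand is free, and therefore
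\[
\pi_2(L)=H_2(\widetilde L)=H_2(\widetilde N)\oplus\Z\pi\cdot\sigma .
\]
Form $K$ by attaching a $3$-cell along $\sigma$. The chain complex of $\widetilde K$ is the direct sum of $C_*(\widetilde N)$ and an isomorphism $\Z\pi\to\Z\pi\cdot\sigma$. Hence both $\widetilde N\to\widetilde K$ and $N\to K$ induce isomorphisms on homology.

Define $\rho:L\to L$ by pinching a $2$-sphere off the interior of the $2$-cell of $s$ and mapping this sphere by $-\sigma$. The lift of $\rho$ is the identity on $\widetilde N$ and sends the chain $e$ to $e-\sigma=\delta$. Thus $\rho_*(\sigma)=0$, and $\rho$ extends to $K$. This extension and $\sigma$ together give a map $K\vee\mathbb S^2\to L$ which is an isomorphism on fundamental groups and on the homology of universal covers. It is a homotopy equivalence by Whitehead's theorem.
\end{proof}

We now describe how such a complex will be shown to have homotopy dimension three. The argument resembles one of Conner and Kent, who reduce from Hausdorff spaces to Peano continua by passing to the image of a homotopy equivalence. To exclude a one-dimensional model, they send the boundary of a disc into the model and back. On the way the map must factor through a dendrite, and this contradicts what is known about the round trip \cite[Sections 4 and 5]{CK}.

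We will send a finite complex with $H^1=0$ into a two-dimensional model and back. The role of the dendrite is played by a Peano continuum whose first and second \v{C}ech cohomology groups vanish. Such a continuum need not be simply connected, but it can only carry a finitely generated perfect subgroup. The group \eqref{pres} is designed to have torsion and no nontrivial subgroup of this kind.

\section{Studying two-dimensional compacta}

A \emph{compactum} is a compact metrizable space, and a \emph{Peano continuum} is a connected, locally connected compactum. Both classes are closed under taking Hausdorff continuous images. We write $\cH^*$ for \v{C}ech cohomology, with integer coefficients unless others are shown. We will use the following standard facts about compacta \cite{ES,Engelking,HW}.

\begin{enumerate}[(a)]
\item\label{fa} If $\dim C\leq 2$ and $D\subset C$ is closed, then $\dim D\leq2$ and the restriction $\cH^2(C)\to\cH^2(D)$ is onto. A finite union of closed sets of dimension at most two has dimension at most two.
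\item\label{fb} \v{C}ech cohomology takes inverse limits to direct limits. An inverse limit of compacta of dimension at most two has dimension at most two.
\item\label{fc} The Mayer--Vietoris sequence is exact for every cover by two closed sets.
\item\label{fd} We have $\cH^1(C)=0$ if and only if every map $C\to\R/\Z$ lifts to $\R$.
\end{enumerate}

\begin{defn}
A compactum $C$ is \emph{thin} if $\dim C\leq 2$ and $\cH^2(C)=0$.
\end{defn}

By (\ref{fa}), closed subsets of thin compacta are thin.

\begin{lem}\label{image}
Let $X$ be a Hausdorff space of covering dimension at most two which is homotopy equivalent to a finite complex $Y$ with $H^2(Y;\Z)=0$. Then every compactum $C\subset X$ is thin.
\end{lem}

\begin{proof}
Choose maps $f:Y\to X$ and $g:X\to Y$ and a homotopy $h$ from the identity of $X$ to $f\circ g$. The set $C'=h(C\times[0,1])\cup f(Y)$ is a compactum. It is closed in $X$, so $\dim C'\leq 2$, and $\cH^2(C')\to\cH^2(C)$ is onto. This homomorphism is also zero, because the inclusion $C\to C'$ is homotopic to a map which factors through $Y$.
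\end{proof}

The next two lemmas extend to compacta Adams's observation that the vanishing of $H_2$ passes from a $2$-complex to its infinite cyclic covers. The groups involved need not be finitely generated.

\begin{lem}\label{recurrence}
Let $\alpha,\beta:U\to V$ be homomorphisms of abelian groups such that $\alpha+\beta$ is onto. For any $v_1,\dots,v_n\in V$ there are $w_1,\dots,w_{n+1}\in U$ with $\alpha w_j+\beta w_{j+1}=v_j$ for $1\leq j\leq n$.
\end{lem}

\begin{proof}
There is nothing to prove for $n=0$. For $n\geq1$, induction gives $d_1,\dots,d_n\in U$ with
\[
\alpha d_j+\beta d_{j+1}=v_{j+1}-v_j\qquad(1\leq j\leq n-1).
\]
Choose $w_1$ with $(\alpha+\beta)w_1=v_1-\beta d_1$, and set $w_{j+1}=w_j+d_j$. The first required equation holds by the choice of $w_1$. Each later one is obtained from its predecessor by adding one of the displayed equations.
\end{proof}

\begin{lem}\label{cover}
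Let $C$ be a thin compactum and $\theta:C\to\R/\Z$ a map. Then every compact subset of the covering space
\[
C_\theta=\{(p,s)\in C\times\R\mid \theta(p)=s+\Z\}
\]
is thin.
\end{lem}

\begin{proof}
For a compact interval $J\subset\R$, let $C_J=C_\theta\cap(C\times J)$. Every compact subset of $C_\theta$ can be translated into some $C_{[0,n]}$, so it suffices to show that $C_{[0,n]}$ is thin for each integer $n\geq1$.

Let $D$ and $D'$ be the preimages under $\theta$ of the arcs $[0,\frac12]$ and $[\frac12,1]$. They cover $C$, and $D\cap D'$ is the disjoint union of $E=\theta^{-1}(\frac12)$ and $E'=\theta^{-1}(0)$. Put
\[
U=\cH^1(D)\oplus\cH^1(D'),\qquad V=\cH^1(E)\oplus\cH^1(E'),
\]
and define $\alpha,\beta:U\to V$ by
\[
\alpha(u,u')=\bigl(u|_E-u'|_E,\ -u'|_{E'}\bigr),\qquad
\beta(u,u')=\bigl(0,\ u|_{E'}\bigr).
\]
Then $\alpha+\beta$ is the difference of restrictions in the Mayer--Vietoris sequence of $C=D\cup D'$. It is onto since $\cH^2(C)=0$.

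Now write $C_{[0,n]}=P\cup P'$, where
\[
P=\bigcup_{j=1}^n C_{[j-1,\,j-\frac12]},\qquad
P'=\bigcup_{j=1}^n C_{[j-\frac12,\,j]} .
\]
These sets are disjoint unions of $n$ copies of $D$ and of $D'$ respectively, so both are thin. Hence $\dim C_{[0,n]}\leq2$, and $\cH^2(C_{[0,n]})$ is the cokernel of the Mayer--Vietoris map
\[
U^n=\cH^1(P)\oplus\cH^1(P')\longrightarrow\cH^1(P\cap P').
\]
The intersection $P\cap P'$ consists of a copy of $E$ at height $j-\frac12$ for $1\leq j\leq n$ and a copy of $E'$ at height $j$ for $1\leq j<n$. For $j<n$, the components of the image of $(w_1,\dots,w_n)$ at heights $j-\frac12$ and $j$ are the two coordinates of $\alpha w_j+\beta w_{j+1}$. The component at height $n-\frac12$ is the first coordinate of $\alpha w_n$, which equals the first coordinate of $\alpha w_n+\beta w$ for any $w\in U$. By Lemma \ref{recurrence} the map is onto, so $\cH^2(C_{[0,n]})=0$.
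\end{proof}

We can now prove the substitute for factoring through a dendrite. A tower of covers over a wild image may go on forever, so we use a minimality argument in place of a count of cells.

\begin{prop}\label{factor}
Let $M$ be a Peano continuum with $\cH^1(M)=0$. Every map $f$ from $M$ to a thin compactum factors through a Peano continuum $A$ with $\cH^1(A)=\cH^2(A)=0$.
\end{prop}

\begin{proof}
For a map $k$ defined on $M$, let $Q_k=\{(p,q)\in M\times M\mid k(p)=k(q)\}$. If $Q\subset M\times M$ is a closed equivalence relation, then $M/Q$ is Hausdorff and hence is a Peano continuum. Let $\mathcal Q$ be the set of closed equivalence relations $Q\subset Q_f$ for which $M/Q$ is thin. It contains $Q_f$, since $M/Q_f$ is homeomorphic to $f(M)$.

Let $\{Q_i\}$ be a nonempty chain in $\mathcal Q$ with intersection $Q$. The natural map $M/Q\to\varprojlim M/Q_i$ is continuous and injective. It is surjective because a nested family of nonempty compact equivalence classes has a common point. It is therefore a homeomorphism, and $Q\in\mathcal Q$ by (\ref{fb}).

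By Zorn's lemma, $\mathcal Q$ has a minimal element $Q$. Let $A=M/Q$ and let $u:M\to A$ be the quotient map. Then $f$ factors through $u$ and $A$ is thin. It remains to show that $\cH^1(A)=0$.

Let $\theta:A\to\R/\Z$ be a map. By (\ref{fd}), $\theta\circ u$ has a lift $\lambda:M\to\R$. The map $k=(u,\lambda)$ sends $M$ into $A_\theta$, and its image is thin by Lemma \ref{cover}. Since $Q_k\subset Q$, we have $Q_k\in\mathcal Q$, and minimality gives $Q_k=Q$. Thus $\lambda$ is constant on the fibers of $u$ and descends to a continuous lift $A\to\R$ of $\theta$. Hence $\cH^1(A)=0$ by (\ref{fd}).
\end{proof}

\section{Proof of Theorem \ref{obstruction}}

\begin{thm}\label{obstruction}
Let $Y$ be a finite connected complex with $H^2(Y;\Z)=0$ and homotopy dimension at most two. Then every finitely generated subgroup of $\pi_1(Y)$ with finite abelianization is contained in a finitely generated perfect subgroup of $\pi_1(Y)$.
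\end{thm}

We first determine what the continuum of Proposition \ref{factor} can contribute to $\pi_1(Y)$.

\begin{lem}\label{perfect}
Let $A$ be a Peano continuum with $\cH^1(A)=\cH^2(A)=0$, and let $v:A\to Y$ be a map to a connected complex. Then $\Gamma=v_*\bigl(\pi_1(A)\bigr)$ is finitely generated and perfect.
\end{lem}

\begin{proof}
Pull the universal cover of $Y$ back to $A$, and let $\widehat A$ be the component containing the base point. Since $A$ is connected and locally path connected, $\widehat A\to A$ is a regular covering with deck group $\Gamma$. Since $A$ is compact, there is a relatively compact open set $O\subset\widehat A$ whose translates cover $\widehat A$. Only finitely many $\gamma\in\Gamma$ satisfy $\gamma O\cap O\neq\emptyset$, and these generate $\Gamma$ because $\widehat A$ is connected.

If $\Gamma$ is not perfect, then it maps onto $\Z/p$ for some prime $p$. The quotient of $\widehat A$ by the kernel is a connected principal $\Z/p$-bundle over $A$, so $\cH^1(A;\Z/p)\neq0$. This contradicts the exactness of the coefficient sequence
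\[
\cH^1(A)\longrightarrow\cH^1(A;\Z/p)\longrightarrow\cH^2(A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $H\leq\pi_1(Y)$ be finitely generated with finite abelianization. Finitely many of the relations among a finite set of generators of $H$ already force the abelianization to be finite. The corresponding presentation complex $M$ is a Peano continuum with $\cH^1(M)=0$, and there is a map $m:M\to Y$ with $m_*\bigl(\pi_1(M)\bigr)=H$.

Let $X$ be a Hausdorff space of covering dimension at most two, with inverse homotopy equivalences $f:Y\to X$ and $g:X\to Y$. The image of $f\circ m$ is thin by Lemma \ref{image}. By Proposition \ref{factor}, $g\circ f\circ m$ factors through a map $v:A\to Y$, where $A$ is a Peano continuum with $\cH^1(A)=\cH^2(A)=0$. The image of $v_*$ is finitely generated and perfect by Lemma \ref{perfect}. Since $g\circ f\circ m$ is homotopic to $m$, a change of base point carries this image to a subgroup containing $H$.
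\end{proof}

\section{Proof of Theorem \ref{main}}

Let $F$ be the free group on $x,y,t$. Write $z=(xy)^3$, $a=tzt^{-1}$ and $b=x^{-1}a$, so that $x=ab^{-1}$ in $F$. The relators of \eqref{pres} are
\[
r_1=xyx(yxy)^{-1},\qquad r_2=aba(bab)^{-1},\qquad r_3=x^3 .
\]
Let $R$ be their normal closure, so that $G=F/R$. We need two classical facts about the braid group on three strands.

\begin{lem}\label{tetra}
The group $T=\langle x,y\mid xyx=yxy,\ x^3=1\rangle$ is isomorphic to $\SL_2(\F_3)$ by
\[
x\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
y\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
This isomorphism sends $z=(xy)^3$ to $-I$.
\end{lem}

\begin{proof}
The two matrices satisfy the relations, generate $\SL_2(\F_3)$, and give $z=-I$. So it suffices to show that $|T|\leq24$. The braid relation implies that $y$ is conjugate to $x$, that $z$ is central, and that
\[
z=(xyx)^2=(x^2y)^2=(y^2x)^2 .
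\]
Since $x^3=y^3=1$, the elements $x^2y$ and $y^2x$ are inverse to each other. Hence $z^2=1$. The group $T/\langle z\rangle$ is generated by $u=xyx$ and $v=xy$, which satisfy $u^2=v^3=(v^{-1}u)^3=1$. It is therefore a quotient of the alternating group $A_4$.
\end{proof}

The second fact expresses the Borromean braid as a commutator of pure braids. It accounts for the elements of order three in the crystallographic quotient of the braid group studied in \cite{GGO}.

\begin{lem}\label{borromean}
If elements $a,b$ of a group satisfy $aba=bab$, then $b$ is conjugate to $a$ and
\[
(ab^{-1})^3=a^2b^2a^{-2}b^{-2}.
\]
\end{lem}

\begin{proof}
We have $b=(ab)a(ab)^{-1}$. The braid relation also gives $a^{-1}b^{-1}a=ba^{-1}b^{-1}$ and $b^{-1}a^2b=ab^2a^{-1}$. Therefore
\begin{align*}
(ab^{-1})^3&=ab^{-1}a^2\,(a^{-1}b^{-1}a)\,b^{-1}\\
&=a\,(b^{-1}a^2b)\,a^{-1}b^{-2}=a^2b^2a^{-2}b^{-2}.\qedhere
\end{align*}
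\end{proof}

\begin{prop}\label{module}
The relation module $R/[R,R]$ is generated by $r_1$ and $r_2$.
\end{prop}

\begin{proof}
Lemma \ref{tetra} gives $z^2\in R$, so $a^2\in R$. Since $a$ and $b$ are conjugate in $G$, also $b^2\in R$. By Lemma \ref{borromean}, the relator $r_3=(ab^{-1})^3$ is congruent to $a^2b^2a^{-2}b^{-2}$ modulo the normal closure of $r_2$. This last word lies in $[R,R]$.
\end{proof}

Let $S=\langle a,b\mid aba=bab,\ a^2=1\rangle$, the symmetric group of degree three. In $S$ the element $ab^{-1}$ has order three and is inverted by $a$. Form the amalgam
\[
B=T*_{\langle x\rangle}S,
\]
in which $x\in T$ is identified with $ab^{-1}\in S$.

\begin{lem}\label{structure}
The group $G$ is the HNN extension $\langle B,t\mid tzt^{-1}=a\rangle$, whose associated subgroups have order two. In particular, $G$ is virtually free and $x$ has order three in $G$.
\end{lem}

\begin{proof}
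Add $a$ and $b$ to \eqref{pres} as generators, with the defining relations $tzt^{-1}=a$ and $x=ab^{-1}$. Then add the relation $a^2=1$, which is a consequence of the others by Lemma \ref{tetra}. The result is the standard presentation of the HNN extension. So $G$ is the fundamental group of a finite graph of finite groups. Its vertex groups embed, and it is virtually free \cite[II.2.6]{Serre}.
\end{proof}

\begin{prop}\label{noperfect}
Every finitely generated perfect subgroup of $G$ is trivial.
\end{prop}

\begin{proof}
Recall that a group is \emph{hypoabelian} if it has no nontrivial perfect subgroup. Free groups and solvable groups are hypoabelian. If a homomorphism has hypoabelian kernel and hypoabelian target, then its domain is hypoabelian. We will also use the following consequence of Bass--Serre theory \cite{Serre}: a homomorphism from the fundamental group of a graph of groups has free kernel if it is injective on each vertex group.

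Put $B_n=t^nBt^{-n}$, $a_n=t^nat^{-n}$ and $z_n=t^nzt^{-n}$. By Lemma \ref{structure}, the kernel of the map $G\to\Z$ which kills $B$ and sends $t$ to $1$ is the amalgam of the groups $B_n$, $n\in\Z$, along the identifications $a_{n-1}=z_n$. A finitely generated perfect subgroup of $G$ lies in this kernel, and so is conjugate into some $G_n=\langle B_0,\dots,B_n\rangle$. Setting $G_{-1}=\langle z_0\rangle$, we have
\[
G_n=G_{n-1}*_{\langle z_n\rangle}B_n\cong G_{n-1}*_{\langle z\rangle}T*_{\langle x\rangle}S\qquad(n\geq0).
\]
We show by induction that $G_n$ is hypoabelian. This is clear for $n=-1$, so suppose that it holds for $G_{n-1}$.

The matrix $\operatorname{diag}(1,-1)$ is an involution which inverts the image of $x$ in Lemma \ref{tetra}. Sending $a$ to this matrix extends the embedding of $T$ to a homomorphism $B\to\GL_2(\F_3)$ which is injective on both $T$ and $S$. The induced homomorphism
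\[
G_n\longrightarrow \Pi=G_{n-1}*_{\langle z\rangle}\GL_2(\F_3),\qquad z=-I,
\]
has free kernel. Thus it is enough to show that $\Pi$ is hypoabelian.

Killing $G_{n-1}$ maps $\Pi$ onto the solvable group $\PGL_2(\F_3)\cong S_4$. Let $\Lambda$ be the kernel. The quotient of the Bass--Serre tree of $\Pi$ by $\Lambda$ is a star with $24$ edges. Accordingly, $\Lambda$ is the amalgam over $\langle z\rangle$ of the $24$ groups $gG_{n-1}g^{-1}$, where $g$ runs through coset representatives of $\{\pm I\}$ in $\GL_2(\F_3)$. Each such $g$ commutes with $z$, so the isomorphisms $ghg^{-1}\mapsto h$ combine to give a homomorphism $\Lambda\to G_{n-1}$. It is injective on the vertex groups, so its kernel is free. Hence $\Lambda$ is hypoabelian, and so is $\Pi$.
\end{proof}

We recall the two theorems of the introduction as we prove them.

\begin{thmA}
Let $G$ be the group \eqref{pres}.
\begin{enumerate}
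\item The group $G$ is virtually free. It is the fundamental group of a finite $3$-complex $K$ with the integral homology of a circle such that $K\vee\mathbb S^2$ is homotopy equivalent to a finite $2$-complex.
\item Every finite connected complex $Y$ with $\pi_1(Y)\cong G$ and $H_2(Y;\Z)=0$ has homotopy dimension at least three.
\end{enumerate}
\end{thmA}

\begin{proof}
In the abelianization of $F$, the relators $r_1,r_2,r_3$ become $x-y$, $x$ and $3x$. Hence $H_1(G)\cong\Z$, generated by $t$, and the $2$-complex $N$ of $\langle x,y,t\mid r_1,r_2\rangle$ has the homology of a circle.

\emph{Statement \textup{(1)}.} The group $G$ is virtually free by Lemma \ref{structure}. Proposition \ref{module} allows us to apply Proposition \ref{plus} with $s=r_3$, and this produces $K$.

\emph{Statement \textup{(2)}.} Since $H_1(Y)\cong\Z$ and $H_2(Y)=0$, the universal coefficient theorem gives $H^2(Y;\Z)=0$. If $Y$ had homotopy dimension at most two, Theorem \ref{obstruction} would place $\langle x\rangle\cong\Z/3$ in a finitely generated perfect subgroup of $G$. This is impossible by Proposition \ref{noperfect}.
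\end{proof}

The complex $K$ is a retract of $K\vee\mathbb S^2$, so it is dominated by a finite $2$-complex and satisfies $D(2)$. By statement (2) its homotopy dimension is three. This proves Corollary \ref{dtwo}.

\begin{thmB}
The relation module of \eqref{pres} is generated by the first two relators, but every finite presentation of $G$ has at least as many relators as generators. Thus \eqref{pres} has relation gap one.
\end{thmB}

\begin{proof}
The first assertion is Proposition \ref{module}. Let $Y$ be the $2$-complex of a presentation of $G$ with $n$ generators and $m$ relators. Since $H_1(Y)\cong\Z$, the free abelian group $H_2(Y)$ has rank $\chi(Y)=1-n+m$. By Theorem \ref{main}(2) this rank is positive, so $m\geq n$.

In particular, $R$ needs exactly three normal generators in $F$. The relation module needs exactly two generators, because it maps onto the image of $R$ in $F/[F,F]$, which is $\Z^2$ with trivial action.
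\end{proof}

\section{Example}

The complex $K$ of Theorem \ref{main} loses its third dimension under two more simple operations.

\begin{prop}\label{close}
Attaching one $2$-cell to $K$ gives a contractible complex. Also, $K$ has a finite cover of homotopy dimension at most two.
\end{prop}

\begin{proof}
Attach a $2$-cell along $t$. The result is acyclic because $t$ generates $H_1(K)$. In its fundamental group $a=z$, so this element both inverts $x$ and commutes with it. Since $x^3=1$, it follows that $x=1$ and then that $y=1$. An acyclic, simply connected complex is contractible.

The cover of $K$ corresponding to a free subgroup of finite index is a finite $D(2)$ complex with free fundamental group. Every such complex is homotopy equivalent to a finite wedge of circles and $2$-spheres \cite[Proposition 3.3]{Wall}.
\end{proof}

Since $G$ has torsion, $K$ is not aspherical. So the analogue of Whitehead's asphericity conjecture is false for $D(2)$ complexes.

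Our obstruction applies only when $H^2$ vanishes, and so it detects one extra relator but no more. The following example shows what this leaves undecided.

\begin{example}
Let $G^{*k}$ be the free product of $k$ copies of $G$, with the $3k$ generators coming from \eqref{pres}. Its relation module is generated by $2k$ elements. Projecting to the first factor shows that the element $x$ of that factor lies in no finitely generated perfect subgroup of $G^{*k}$. A presentation on these generators with $2k$ relators would give a $2$-complex with $H^2=0$, contrary to Theorem \ref{obstruction}. Thus the relation gap lies between $1$ and $k$.
\end{example}

\begin{quest}
Is the relation gap of this presentation of $G^{*k}$ equal to $k$?
\end{quest}

\begin{quest}
Does the conclusion of Theorem \ref{obstruction} fail for some finite aspherical $D(2)$ complex $Y$ with $H^2(Y;\Z)=0$?
\end{quest}

\end{document}
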